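\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cont}{\mathcal{H}^\gamma_\infty}

\begin{document}
\title[Quasiconformal parametrization of three-spheres]{Quasiconformal parametrization of three-spheres with almost maximal Yamabe constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Riemannian three-sphere whose Yamabe constant is at least $1-\delta$ times that of the round sphere admits a diffeomorphism onto the round sphere with dilatation at most $1+C\sqrt\delta$, provided $\delta$ is below an absolute threshold. Equivalently, its conformal class contains a metric uniformly $C\sqrt\delta$-close to a round one. No curvature bound is assumed, and the exponent $1/2$ is optimal. The proof confines the distortion produced by the Ricci flow to sets of dimension less than two, and shows that conformal strain can be undone on such sets.
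\end{abstract}
\maketitle

\section{Introduction}

The {\it quasiconformal uniformization problem} asks which spaces homeomorphic to $\Sp^n$ can be mapped onto it quasiconformally, and with what dilatation. Much is known for $n=2$. Bonk and Kleiner \cite{BK} treated Ahlfors regular spheres, Rajala \cite{Raj} found the exact criterion for spheres of finite area, and Romney \cite{Rom} determined the optimal universal dilatation in Rajala's theorem. Weakly quasiconformal parametrizations exist for all spheres of finite area \cite{MeW,NR}. These results extend the classical fact that every Riemannian two-sphere is conformally round.

For $n=3$, uniform bounds are problematic even for Riemannian metrics. Semmes \cite{Sem} showed that the Bonk--Kleiner hypotheses no longer suffice. In the positive direction, Huang, Bian and Li \cite{HBL} recently answered a question of Heinonen and Semmes by parametrizing chord-arc hypersurfaces with small constant $\kappa$, with dilatation $1+C\kappa^{1/11}$. Their hypothesis concerns an embedding. The criterion in this paper is intrinsic and conformally invariant, and it involves a single number.

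We fix some terminology. The {\it linear dilatation} $H(f)$ of a diffeomorphism between Riemannian manifolds is the supremum of the ratio of the largest to the smallest singular value of $Df$. The {\it modulus} $\Mod\Gamma$ of a curve family in a three-manifold is the infimum of $\int\rho^3$ over Borel functions $\rho\geq0$ with integral at least $1$ along each curve of $\Gamma$. A homeomorphism is {\it $K$-quasiconformal} if it changes every modulus by a factor between $1/K$ and $K$. For a diffeomorphism one can take $K=H(f)^2$. The {\it Yamabe constant} of a metric $g$ on $\Sp^3$ with scalar curvature $R$ is
$$Y(g)=\inf_{u\neq0}\frac{\int(8|\nabla u|^2+Ru^2)\,dg}{(\int u^6\,dg)^{1/3}}.$$
Let $g_*$ be the round metric and $Y_*=Y(g_*)$. By Aubin \cite{Aub} and Schoen \cite{Sch}, $Y(g)\leq Y_*$, with equality only when $g$ is conformally round.

Mazurowski and Yao \cite[Qu.~1]{MY} asked in what sense this rigidity is stable. If $Y(g)>0$, multiplying $g$ by the fourth power of a Green's function of the conformal Laplacian gives a complete, scalar-flat, asymptotically flat metric $g_0$ on $N=\Sp^3\setminus\{\text{point}\}$, called a {\it blow-up} of $g$. They prove the following.

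\begin{thm}{(Mazurowski--Yao)}\label{thm:MY}
Suppose $Y(g)\geq(1-\delta)Y_*$ with $\delta$ small. Then every bounded smooth domain $\Omega$ in a blow-up of $g$ satisfies
$$\operatorname{area}(\partial\Omega)\geq(1-\epsilon(\delta))(36\pi)^{1/3}\vol(\Omega)^{2/3},$$
where $\epsilon(\delta)\to0$ as $\delta\to0$. Moreover, as $\delta\to0$ the blow-ups converge to $\RR^3$ in the $d_p$ sense of Lee, Naber and Neumayer \cite{LNN}, for each $3<p<\infty$.
\end{thm}

The $d_p$ theory compares metrics in $L^p$ for finite $p$, which leaves the pointwise dilatation uncontrolled. Our main result controls it, with the optimal rate.

\begin{thm}\label{thm:main}
There are absolute constants $\delta_0,C>0$ with the following property. If $g$ is a smooth metric on $\Sp^3$ with $Y(g)\geq(1-\delta)Y_*$, where $0<\delta\leq\delta_0$, then there is a diffeomorphism $f:(\Sp^3,g)\to(\Sp^3,g_*)$ with $H(f)\leq1+C\sqrt\delta$. In particular,
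\begin{equation}\label{equ:modulus}
(1+C\sqrt\delta)^{-2}\Mod\Gamma\leq\Mod f\Gamma\leq(1+C\sqrt\delta)^2\Mod\Gamma
\end{equation}
for every curve family $\Gamma$, and for some smooth function $\varphi$ we have everywhere
$$(1+C\sqrt\delta)^{-2}f^*g_*\leq e^{2\varphi}g\leq(1+C\sqrt\delta)^2f^*g_*.$$
\end{thm}

A pointwise conclusion is unusual in stability problems for scalar curvature. Metrics of almost nonnegative scalar curvature can shrink a curve almost to a point \cite{LNN,KX}, so that even Gromov--Hausdorff stability fails for the Geroch problem. In the Yamabe problem, Theorem \ref{thm:main} shows that all degeneration is absorbed by a diffeomorphism and a conformal factor. A different comparison between Yamabe quotients and quasiconformality, for domains in $\RR^3$, appears in \cite{MY2}.

The order $\sqrt\delta$ in \eqref{equ:modulus} is optimal, even among homeomorphisms; see Proposition \ref{prop:sharp}. Some topological hypothesis is necessary, since $\Sp^2\times\Sp^1$ carries metrics with Yamabe constant arbitrarily close to $Y_*$ \cite{Kob}. By the classification in \cite{BN,AN}, it is enough to assume that the manifold is closed and connected with vanishing first Betti number.

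Our method needs both dimension three and the smallness of $\delta$. We do not know whether every positive lower bound on $Y(g)$ gives a bound on the least dilatation.

Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line. Other dependence is indicated.

\section{Prescribing strain on sets of dimension less than two}\label{sec:strain}

For a vector field $v$ on $\RR^3$, let $Sv$ be the traceless symmetric part of $Dv$. The equation $Sv=P$ is the infinitesimal Beltrami equation, and it is overdetermined. The two lemmas of this section solve it approximately on thin sets. They are our substitute for the measurable Riemann mapping theorem.

The underlying reason is that a nonzero traceless symmetric matrix has rank at least two. The corresponding dimension bound for divergence-free measures is contained in \cite{ADHR}. We need a quantitative statement for sets of small content, which we prove by a martingale argument in the spirit of \cite{ASW}.

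Fix $\gamma=15/8$, and let $\cont(E)$ be the infimum of $\sum(\operatorname{diam}E_i)^\gamma$ over countable covers of $E$. In this section $B_r$ is the ball of radius $r$ about the origin, and $\mathcal P$ is the set of traceless symmetric matrix fields $P\in C^1_c(B_1)$ with $|P|+|DP|\leq1$.

\begin{lemm}\label{lemm:dual}
For each $\tau\in(0,1)$ there is $\theta_0\in(0,1)$ such that the following holds. Let $E$ be compact with $\cont(E)\leq\theta_0$. Let $\sigma$ be a measure on $E$ of total variation $1$ with values in the traceless symmetric matrices, and let $m$ be a matrix-valued measure of total variation at most $\theta_0$. If $F=\sigma+m$ satisfies $\int Dv:dF=0$ for all $v\in C_c^\infty(B_2;\RR^3)$, then $\int P:dF<\tau$ for all $P\in\mathcal P$.
\end{lemm}

\begin{proof}
Put $\mu=|\sigma|+|m|$, of mass at most $2$, and $\beta=1/100$. Let $M\geq100/\tau$ be a large integer depending on $\tau$. Consider the half-open $M$-adic cubes of side $M^{-k}$, $k\geq1$, translated by a vector $\omega\in[0,1)^3$. Let $Q_k(x)$ be the cube of side $M^{-k}$ containing $x$. Call a child of $Q$ {\it central} if its distance to $\partial Q$ is at least $M^{-\beta}$ times the side of $Q$.

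Let $X_1$ be the set of $x$ such that, for some $k$, more than $\beta k$ of the cubes $Q_2(x),\dots,Q_{k+1}(x)$ are not central. For fixed $x$ and uniformly random $\omega$, the positions of these cubes in their parents are independent and uniform. The maximal ergodic inequality shows that $x\in X_1$ with probability at most $CM^{-\beta}$. By Fubini's theorem we can fix $\omega$ with $\mu(X_1)\leq\tau/10$. From now on we use only the first-generation cubes meeting $B_1$ and their descendants. We ignore cubes of measure zero.

Set $p_Q=F(Q)/\mu(Q)$. This defines a martingale bounded by $1$. Call $Q$ {\it clean} if $|m|(Q)\leq M^{-6}\mu(Q)$, and {\it steady} if
$$\sum_{Q'}\mu(Q')|p_{Q'}-p_Q|^2\leq M^{-12}\mu(Q),$$
where $Q'$ runs over the descendants six generations below $Q$. The union $X_2$ of the cubes that are not clean has $\mu(X_2)\leq M^6\theta_0$. By orthogonality of martingale differences, the measures of the cubes that are not steady sum to at most $12M^{12}$. Hence, for some $J=J(\tau)$, the set $X_3$ of points lying in more than $J$ such cubes has $\mu(X_3)\leq\tau/10$.

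We claim that if $Q$ is clean and steady and $|p_Q|\geq\tau/10$, then each central child $Q'$ satisfies
\begin{equation}\label{equ:child}
\mu(Q')\leq M^{-2+3\beta}\mu(Q).
\end{equation}
Rescale so that $Q$ has side $1$ and $\mu(Q)=1$. For smooth $\phi$ supported in the interior of $Q$ we have $\int(dF)\nabla\phi=0$. Freezing $\nabla\phi$ on cubes of side $M^{-6}$ and using both properties of $Q$ gives
$$\Big|\sigma(Q)\int\nabla\phi\,d\mu\Big|\leq CM^{-6}\|\phi\|_{C^2}.$$
The matrix $\sigma(Q)$ is traceless and symmetric, with norm at least $\tau/20$. So two of its eigenvalues have modulus at least $c\tau$. For unit vectors $e$ in the plane $\Pi$ spanned by the corresponding eigenvectors, it follows that $|\int\partial_e\phi\,d\mu|\leq CM^{-5}\|\phi\|_{C^2}$.

Take $0\leq\phi\leq1$ equal to $1$ on $Q'$ and supported in $3Q'$, with $\|\phi\|_{C^2}\leq CM^2$. Every translate of $\phi$ by a vector in $\Pi$ of length at most $M^{-\beta}/2$ is supported in the interior of $Q$, and therefore has integral at least $\mu(Q')-CM^{-3}$. There are $cM^{2-2\beta}$ such translates with disjoint supports. This proves \eqref{equ:child} for large $M$.

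Let $\mathcal S$ consist of the maximal cubes with $|p_Q|<\tau/10$. Let $X_4$ be the set of points of $E$ in our first-generation cubes that lie neither in a cube of $\mathcal S$ nor in $X_1\cup X_2\cup X_3$. For $x\in X_4$ and $k\geq0$, \eqref{equ:child} gives
$$\mu(Q_{k+1}(x))\leq2M^{-(2-3\beta)((1-\beta)k-J)}\leq C(\tau)M^{-\gamma(k+1)}.$$
Thus $\mu(X_4)\leq C(\tau)\theta_0$. Freezing $P$ on each cube of $\mathcal S$, and using $\mu(\RR^3\setminus E)\leq\theta_0$, we obtain
$$\int P:dF\leq2\Big(\frac\tau{10}+\frac2M\Big)+\sum_{i=1}^4\mu(X_i)+\theta_0<\tau$$
when $\theta_0$ is small.
\end{proof}

\begin{lemm}\label{lemm:strain}
Let $\tau\in(0,1)$. There is $\theta_1(\tau)>0$ such that, for every $P\in\mathcal P$ and every compact $E$ with $\cont(E)\leq\theta_1(\tau)$, some $v\in C_c^\infty(B_3;\RR^3)$ satisfies
$$|Sv-P|\leq\tau\ \text{ on }E,\qquad |Dv|+\dist(\cdot,\RR^3\setminus E)\,|D^2v|\leq C(\tau)\ \text{ on }\RR^3.$$
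\end{lemm}

\begin{proof}
Take $\theta_1=\theta_0(\tau/2)$. We first find $u\in C_c^\infty(B_2;\RR^3)$ with $|Su-P|\leq\tau/2$ on $E$ and $|Du|\leq1/\theta_1$. Suppose there is none. Apply the Hahn--Banach theorem to the point $(P|_E,0)$ and the subspace of pairs $(Su|_E,Du)$ in $C(E)\times C(\overline{B_2})$. It gives a traceless symmetric measure $\sigma$ on $E$, normalized to have total variation $1$, and a matrix-valued measure $m$, such that $\sigma+m$ annihilates every $Du$ and
$$\int P:d\sigma\geq\tau/2+\|m\|/\theta_1.$$
Then $\|m\|\leq\theta_1$ and $\int P:d(\sigma+m)\geq\tau/2$, contrary to Lemma \ref{lemm:dual}.

Next let $\{\chi_Q\}$ be a Whitney partition of unity on the interior of $E$. The sides $\ell_Q$ of the cubes are at most $C$. If $\ell_Q\|D^2u\|_\infty>1$, let $u_Q$ be the mollification of $u$ at scale $\lambda\ell_Q$, with $\lambda$ small. Otherwise put $u_Q=u$. The sum in $v=u+\sum\chi_Q(u_Q-u)$ is finite, so $v$ is smooth. On the support of $\chi_Q$ we have
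$$|u_Q-u|\leq\frac{\lambda\ell_Q}{\theta_1},\quad |Du_Q|\leq\frac1{\theta_1},\quad |D^2u_Q|\leq\frac{C}{\theta_1\lambda\ell_Q},\quad |Su_Q-P|\leq\frac\tau2+C\lambda.$$
Hence $|Sv-P|\leq\tau/2+C\lambda/\theta_1$ on $E$. The choice $\lambda=c\tau\theta_1$ gives all the assertions.
\end{proof}

\section{A Hessian inequality for the Green's function}\label{sec:green}

From now on $Y(g)\geq(1-\delta)Y_*$ with $\delta$ small, and $(N,g_0)$ is a blow-up of $g$. It is asymptotically flat of order one in inverted normal coordinates. By conformal invariance,
\begin{equation}\label{equ:sobolev}
(1-\delta)\frac{Y_*}8\|u\|_{L^6}^2\leq\int_N|\nabla u|^2\,dg_0
\end{equation}
for compactly supported $u$, and hence for $u$ with $u=O(|x|^{-1})$ and $\nabla u=O(|x|^{-2})$. On $\RR^3$, with $\delta=0$, equality holds for $(1+|x|^2)^{-1/2}$. These properties persist when $g_0$ is multiplied by a constant, and we rescale freely.

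For $z\in N$, let $G_z$ be the Green's function of the Laplacian that vanishes at infinity and is asymptotic to $1/\dist(z,\cdot)$ at $z$. Put $b_z=1/G_z$ and $q_z=b_z^2/2$. The usual expansions of $G_z$ show that $q_z$ is of class $C^{2,1}$, with bounded Hessian, and that $|\nabla b_z|\to1$ both at $z$ and at infinity.

On $\RR^3$ the Hessian of $q_z$ is the metric. The next lemma estimates the error on $N$. It combines the monotonicity computation of \cite{MuW,AMO} with the transplantation of test functions used in \cite{BN,MY}.

\begin{lemm}\label{lemm:hessian}
For all $z\in N$ and $\rho>0$,
$$\int_{\{b_z\leq\rho\}}(1+|\nabla b_z|^3)\,dg_0\leq C\rho^3,\qquad\int_{\{b_z\leq\rho\}}|\nabla^2q_z-g_0|^{3/2}\,dg_0\leq C\delta^{3/4}\rho^3.$$
\end{lemm}

\begin{proof}
Drop the subscript $z$, and set $w=|\nabla b|$ and $n=\nabla b/w$. Since $G$ is harmonic, the tensor $\Theta=\nabla^2q-w^2g_0$ is traceless, and
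\begin{equation}\label{equ:hessG}
|\nabla G|=b^{-2}w,\qquad\nabla^2G=-b^{-3}\big(\Theta+w^2(g_0-3n\otimes n)\big).
\end{equation}
Let $\Sigma_s=\{G=s\}$. For regular values $s$, the maximum principle and $N\cong\RR^3$ imply that $\Sigma_s$ is connected, and $\int_{\Sigma_s}|\nabla G|=4\pi$. By the divergence theorem, $W(s)=\int_{\Sigma_s}|\nabla G|^2$ extends to a locally absolutely continuous function with $W'(s)=\int_{\Sigma_s}\nabla^2G(n,n)$. Stern's inequality \cite{Ste}, in the form recorded in \cite[Sec.~3]{Mia}, states that for regular values $s_1<s_2$,
$$W'(s_2)-W'(s_1)\geq\int_{s_1}^{s_2}\Big(\frac12\int_{\Sigma_s}\frac{|\nabla^2G|^2}{|\nabla G|^2}-2\pi\chi(\Sigma_s)\Big)ds.$$
Substituting \eqref{equ:hessG} and $\chi\leq2$ gives, in the sense of distributions,
$$W''\geq\mathcal E+\frac{3W'}s-\frac{3W}{s^2}-4\pi,\qquad\mathcal E=\frac{s^2}2\int_{\Sigma_s}\frac{|\Theta|^2}{w^2}.$$
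Write $W=s^2(4\pi-m)$, and regard $m$ and $\mathcal E$ as functions of $r=-\log s$. The inequality becomes
\begin{equation}\label{equ:ode}
m-m''\geq\mathcal E\geq0.
\end{equation}
Since $w\to1$ at both ends, $m\to0$ as $r\to\pm\infty$. The maximum principle gives $m\geq0$.

Let $U=(1+b^2)^{-1/2}$ and $V=\int_{\RR^3}(1+|x|^2)^{-3}dx$. By the coarea formula, $\int|\nabla U|^2$ has its Euclidean value, and
$$\int U^6w^2=V,\qquad\int U^6w^3=V-I,\qquad\text{where }I=\int_0^\infty\frac{m(\log\rho)\rho^2}{(1+\rho^2)^3}\,d\rho.$$
Thus \eqref{equ:sobolev} yields $\int U^6\leq(1-\delta)^{-3}V$, and the first assertion follows by scaling. The identity $1-3w^2+2w^3=(1-w)^2(1+2w)$ gives
\begin{equation}\label{equ:deficit}
\int U^6(1-w)^2(1+2w)+2I=\int U^6-V\leq C\delta.
\end{equation}
Testing \eqref{equ:ode} against a cutoff function, we get $\int_{-1}^0\mathcal E\,dr\leq CI\leq C\delta$. By the coarea formula, scaling and summation over dyadic shells,
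$$\int_{\{b\leq1,\ w>0\}}|\Theta|^2/w\leq C\delta.$$
Also $\Theta=0$ almost everywhere on $\{w=0\}$. On $\{b\leq1\}$, H\"older's inequality gives
\begin{align*}
\int|\Theta|^{3/2}&\leq\Big(\int|\Theta|^2/w\Big)^{3/4}\Big(\int w^3\Big)^{1/4},\\
\int|w^2-1|^{3/2}&\leq\Big(\int(1-w)^2(1+w)\Big)^{3/4}\Big(\int(1+w)^3\Big)^{1/4}.
\end{align*}
Both are at most $C\delta^{3/4}$, the second by \eqref{equ:deficit}. Since $\nabla^2q-g_0=\Theta+(w^2-1)g_0$, scaling finishes the proof.
\end{proof}

\section{Distortion along the Ricci flow}\label{sec:flow}

Let $g_t$ be the complete solution of $\partial_tg_t=-2\Ric$ starting at $g_0$ that has bounded curvature on compact time intervals. We use two known facts.

First, given $\epsilon>0$, if $\delta$ is small enough then the flow exists for all time and
\begin{equation}\label{equ:pseudo}
t^{1+k/2}|\nabla^k\Rm|\leq\epsilon\quad(0\leq k\leq5),\qquad\operatorname{inj}(g_t)\geq10\sqrt t.
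\end{equation}
Indeed, by Theorem \ref{thm:MY}, Perelman's pseudolocality theorem \cite{Per,CTY} applies on balls of every radius, which gives the case $k=0$. Shi's estimates \cite{Shi} give the derivatives. The isoperimetric inequality also bounds Perelman's entropy from below at all scales, and noncollapsing gives the injectivity radius. See also \cite[Sec.~3]{LNN}.

Second, by Li \cite{Li}, an asymptotically flat flow with nonnegative integrable scalar curvature stays asymptotically flat in the same chart, uniformly on bounded time intervals. If it exists for all time, it converges uniformly to a metric $g_\infty$ isometric to the Euclidean one, and $g_\infty$ is asymptotically flat of positive order in that chart.

We take $\epsilon$ to be a small absolute constant. In particular $|\Ric|\leq1/(200t)$, so between times $s<t$ lengths change by a factor of at most $(t/s)^{1/200}$. Write $B(x,t)$ for the open $g_t$-ball of radius $\sqrt t$ about $x$, and $\lambda B(x,t)$ for the one of radius $\lambda\sqrt t$. The balls $B(x,t)$ increase with $t$.

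Let $\mathcal K$ be the heat kernel of the flow. Since $(\partial_t-\Delta)R=2|\Ric|^2$ and $R=0$ initially,
\begin{equation}\label{equ:duhamel}
0\leq R(x,t)=2\int_0^t\!\!\int\mathcal K(x,t;y,s)|\Ric|^2\,dg_s(y)\,ds\leq C\epsilon/t.
\end{equation}
All solutions of parabolic equations below grow at most polynomially, which justifies the maximum principles and integrations by parts.

\begin{lemm}\label{lemm:green}
If $r\geq1$ and $y\in rB(z,1)$, then $b_z(y)\leq Cr^2$.
\end{lemm}

\begin{proof}
Since $rB(z,1)\subset B(z,r^4)$, rescaling reduces the claim to $r=1$.

We begin with an integral comparison of $g_0$ and $g_1$ of the kind proved in \cite{LNN}. Let $y\in5B(z,1)$ and $s\leq1/2$. Perelman's bound $\mathcal K\geq(4\pi(1-s))^{-3/2}e^{-\ell}$ in terms of the reduced distance $\ell$ \cite[Sec.~9]{Per} can be tested on a path that moves from $(z,1)$ to $(y,3/4)$ and then stays at $y$. This gives
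$$\mathcal K(z,1;y,s)\geq c\exp\Big(-\frac12\int_s^1R(y,t)\,dt\Big).$$
As $dg_s=\exp(\int_s^1R)\,dg_1$, we have $\mathcal K\,dg_s\geq c\,dg_1$. By \eqref{equ:duhamel}, the function $Z=\int_0^{1/2}|\Ric|^2ds$ satisfies $\int_{5B(z,1)}Z\,dg_1\leq C$. Splitting the integral $A=\int_0^1|\Ric|\,ds$ at time $1/(2+Z)$ shows that $A\leq1+\frac1{200}\log(2+Z)$. Therefore
\begin{equation}\label{equ:compare}
\int_{5B(z,1)}e^{6A}dg_1\leq C,\quad e^{-2A}g_1\leq g_0\leq e^{2A}g_1,\quad dg_1\leq dg_0\leq e^{2A}dg_1.
\end{equation}

Let $B=3B(z,1)$, and let $\phi$ be a standard cutoff for $g_1$, supported in $B$ and equal to $1$ on $2B(z,1)$. Unmarked gradients and integrals now refer to $g_0$. By \eqref{equ:compare}, $\int|\nabla\phi|^4\leq C$, and $\vol_0(X)\leq C\vol_1(X)^{1/2}$ for $X\subset B$. For $x\in B(z,1)$ we have
$$\int\langle\nabla G_x,\nabla\phi\rangle=4\pi,\qquad\int_{\{G_x\leq\lambda\}}|\nabla G_x|^2=4\pi\lambda.$$
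Lemma \ref{lemm:hessian}, summed over dyadic shells, bounds $|\nabla G_x|$ in $L^{7/5}(\{G_x>\lambda\})$. By H\"older's inequality there is thus an absolute $\lambda>0$ such that, for all measurable $X\subset B$,
\begin{equation}\label{equ:flux}
\int_{\{G_x>\lambda\}}|\nabla G_x||\nabla\phi|\geq2\pi,\qquad\int_{X\cap\{G_x>\lambda\}}|\nabla G_x||\nabla\phi|\leq C\vol_0(X)^{1/28}.
\end{equation}

Taking $x=z$ shows that $\vol_1(B\cap\{G_z>\lambda\})\geq c$. Since $G_z$ is positive and superharmonic, $\int\chi^2|\nabla\log G_z|^2\leq4\int|\nabla\chi|^2$ for every cutoff $\chi$. By \eqref{equ:compare} and the $L^1$ Poincar\'e inequality on $(B,g_1)$, it follows that $\int_B\log^+(\lambda/G_z)\,dg_1\leq C$.

Now let $y\in B(z,1)$. By the last estimate and Lemma \ref{lemm:hessian}, the $g_0$-volume of
$$X=B\cap\big(\{G_z<\lambda'\}\cup\{G_y>1/\lambda'\}\big)$$
tends to zero uniformly as $\lambda'\to0$. For a small absolute $\lambda'$, \eqref{equ:flux} with $x=y$ gives $\int_{B\setminus X}|\nabla G_y|^2\geq c$. Green's representation formula reads
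$$\int_{\{G_y=s\}}G_z|\nabla G_y|=4\pi\min\{G_y(z),s\}.$$
Integrating over $0<s<1/\lambda'$, we obtain $c\lambda'\leq4\pi G_y(z)/\lambda'$. Since $G_y(z)=G_z(y)$, the lemma follows.
\end{proof}

Extend $q_z$ to positive times by the heat equation $\partial_tq_z=\Delta q_z$, and set
$$T_z=\nabla^2q_z-g_t-2t\Ric.$$
This tensor vanishes on an expanding soliton. Both $\nabla^2q_z$ and $\Ric$ solve the Lichnerowicz heat equation \cite[Ch.~2]{CLN}, while $(\partial_t-\Delta_L)g_t=-2\Ric$. Hence $\partial_tT_z=\Delta_LT_z$.

\begin{lemm}\label{lemm:T}
We have $0\leq q_z(z,1)\leq C$. For $r\geq1$ and $0\leq s\leq1$,
$$\int_{rB(z,1)}|T_z|^{3/2}\,dg_s\leq Ce^r\delta^{3/4}.$$
\end{lemm}

\begin{proof}
In dimension three, $(\partial_t-\Delta)|T_z|\leq V|T_z|$ weakly, where $V=C|\Ric|$. Let $h$ solve $(\partial_t-\Delta)h=3Vh$ with initial value $1$. By \eqref{equ:duhamel} and the Cauchy--Schwarz inequality, $\int_0^t\int\mathcal KV\,dg_s\,ds\leq C\sqrt\epsilon$. Duhamel's formula then gives $h\leq2$. Let $u$ solve the heat equation with initial value $|T_z|^{3/2}$. By concavity, $u^{2/3}h^{1/3}$ is a supersolution for $\partial_t-\Delta-V$. Hence $|T_z|^{3/2}\leq2u$.

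Choose a smooth $\psi$ within $1$ of the $g_1$-distance from $z$, with $g_1$-gradient and Hessian bounded by $C$. The Christoffel symbols change at rate $O(|\nabla\Ric|)$. So \eqref{equ:pseudo} and the bound on length distortion imply $|\Delta_{g_s}e^{-\psi}|\leq Cs^{-3/4}e^{-\psi}$ for $0<s\leq1$. Since $R\geq0$, Gronwall's inequality gives
$$\int ue^{-\psi}dg_s\leq C\int ue^{-\psi}dg_0\leq C\sum_{k\geq1}e^{-k}k^6\delta^{3/4},$$
where the last step uses Lemmas \ref{lemm:hessian} and \ref{lemm:green}. This proves the bound on $T_z$. The same argument gives $\int q_ze^{-\psi}dg_s\leq C$, and the parabolic mean value inequality bounds $q_z(z,1)$.
\end{proof}

We can now estimate the curvature at the sharp rate, and show that distortion accumulates only on sets to which Lemma \ref{lemm:strain} applies.

\begin{prop}\label{prop:thin}
For each $\theta>0$ there is $L=L(\theta)$ such that, for $\delta$ small depending on $\theta$, the number $\eta=L\sqrt\delta$ has the following properties. For all $x\in N$, $t>0$ and $0\leq k\leq5$,
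\begin{gather}
t^{1+k/2}\big(|\nabla^k\Rm|+|\nabla^k\Ric|\big)\leq\eta,\label{equ:small}\\
\cont\Big(\Big\{y\in B(x,t):\int_0^t|\Ric|(y,s)\,ds\geq\eta\Big\}\Big)\leq\theta\,t^{\gamma/2},\label{equ:thin}
\end{gather}
where the content is measured with $g_t$.
\end{prop}

\begin{proof}
Commuting third derivatives of $q_z$ gives
\begin{equation}\label{equ:commute}
|\Rm(\cdot,\cdot,\cdot,\nabla q_z)|\leq C|\nabla T_z|+Ct|\nabla\Ric|.
\end{equation}
Let $a=\sup t|\Rm|\leq\epsilon$. Shi's estimates give $t^{1+k/2}|\nabla^k\Rm|\leq Ca$ for $k\leq5$.

Work at time $1$. Let $e$ be a unit vector at $x$, and put $z=\exp_x(De)$ with $D$ large. By Lemma \ref{lemm:T} and interior parabolic estimates, $|T_z|+|\nabla T_z|\leq C(D)\sqrt\delta$ on $(D+2)B(z,1)$. If $\epsilon$ and $\delta$ are small in terms of $D$, then $|\nabla^2q_z-g_1|\leq1/D$ there. As $q_z\geq0$ and $q_z(z,1)\leq C$, we get $|\nabla q_z|(z,1)\leq C$. Integration along the geodesic from $z$ to $x$ yields
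\begin{equation}\label{equ:gradient}
|\nabla q_z(x,1)+De|\leq C,
\end{equation}
with $C$ independent of $D$. Since $e$ is arbitrary, \eqref{equ:commute} gives $|\Rm|(x,1)\leq Ca/D+C(D)\sqrt\delta$. By scaling, the same bound holds for $a$. Fixing $D$ as a large absolute constant, we conclude that $a\leq C\sqrt\delta$. This proves \eqref{equ:small}.

For \eqref{equ:thin}, we may take $t=1$. Let $q_i,T_i$ correspond to the poles $\exp_x(De_i)$, where $e_1,e_2,e_3$ is an orthonormal basis. By \eqref{equ:gradient} and the Hessian bound, the covectors $-dq_i/D$ are within $1/10$ of an orthonormal basis at each point of $B(x,1)$ at time $1$, if $D$ was chosen large enough. For $y\in B(x,1)$ and $k\geq0$, set
$$I_k=[4^{-k-1},4^{-k}],\qquad\alpha_k(y)=\sqrt\delta+\max_i\sup_{s\in I_k}\sqrt s\,|\nabla T_i|(y,s).$$
Apply interior estimates on $B(y,4^{-k})\times[4^{-k}/8,4^{-k}]$ together with Lemma \ref{lemm:T}. If the balls $B(y_l,4^{-k})$ are disjoint, we obtain
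$$\sum_l(\alpha_k(y_l)-\sqrt\delta)^{3/2}\leq C8^k\delta^{3/4}.$$
In particular $\alpha_k\leq C4^k\sqrt\delta$. Moreover, the set $X_k=\{\alpha_k>2\cdot2^{5k/6}\sqrt\delta\}$ is covered by at most $C2^{7k/4}$ balls $2B(y,4^{-k})$, each of $g_1$-diameter at most $C2^{-0.99k}$. Since $0.99\gamma>7/4$, there is $k_0=k_0(\theta)$ such that $X=\bigcup_{k\geq k_0}X_k$ has content at most $\theta$. For $y\notin X$,
\begin{equation}\label{equ:sum}
\sum_{k\geq0}2^{-0.99k}\alpha_k(y)\leq C(\theta)\sqrt\delta.
\end{equation}

Fix such a $y$. We have $\partial_sq_i=3+2sR+\tr T_i$, so $|\partial_sdq_i|_{g_1}\leq C2^{1.01k}\alpha_k$ for $s\in I_k$. By \eqref{equ:sum}, for small $\delta$ the covectors $-dq_i(y,s)/D$ remain within $1/5$ of a $g_1$-orthonormal basis for all $s\leq1$. For $s\in I_k$, every $g_s$-unit covector is therefore a combination of the $dq_i$ with coefficients at most $C2^{0.01k}$. Now \eqref{equ:commute} gives $|\Rm|(y,s)\leq C2^{1.01k}\alpha_k$. Integrating and using \eqref{equ:sum} again, we find $\int_0^1|\Ric|(y,s)\,ds\leq C(\theta)\sqrt\delta$. Any sufficiently large $L$ gives \eqref{equ:thin}.
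\end{proof}

\section{Proof of main theorem}

The estimates above do not bound the dilatation of the identity map from $g_0$ to $g_t$. We correct this map in successive generations, each time on the thin set where more distortion is still to come. A scheme of successive corrections on small sets is also used in \cite{HBL}, where the corrections involve oscillations with a second-order gain. Here Lemma \ref{lemm:strain} supplies first-order corrections, which is what preserves the sharp rate.

For metrics $g,h$, define the {\it strain} $[h]_g=3h/\tr_gh-g$. It depends only on the conformal class of $h$. When it is small, it is comparable to the logarithm of the linear dilatation of $h$ relative to $g$. Suppose that $[h]_g$ and $g'-g$ are small at a point. Since $[h]_{g'}=[g+[h]_g]_{g'}$, we have there
\begin{equation}\label{equ:change}
|[h]_{g'}-[h]_g|\leq C|g'-g|,\qquad|\nabla^{g'}[h]_{g'}|\leq C\big(|\nabla^g[h]_g|+|\nabla^gg'|\big).
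\end{equation}

\begin{prop}\label{prop:correct}
There are absolute $\theta,\eta_0>0$ such that, if \eqref{equ:small} and \eqref{equ:thin} hold with $\eta\leq\eta_0$, then for each $t_*>0$ there is a compactly supported diffeomorphism $\Psi:(N,g_0)\to(N,g_{t_*})$ with $H(\Psi)\leq1+C\eta$.
\end{prop}

\begin{proof}
We will choose constants $C_1\geq2$, $\Lambda\geq100$, $\theta$ and $\eta_0$, in this order. Within the proof, $C$ is independent of these choices, while terms $O(\eta^2)$ may depend on $C_1$ and $\Lambda$.

{\it The generations.} Let $A(x,t)=\int_t^{t_*}|\Ric|(x,s)\,ds$. Integrating the bound on $\nabla\Ric$ in \eqref{equ:small} gives
\begin{equation}\label{equ:osc}
|A(y,t)-A(x,t)|\leq3\eta\qquad\text{for }y\in\overline{B(x,t)}.
\end{equation}
Set $U_0=N$ and $U_j=\{A(\cdot,0)>7j\eta\}$ for $j\geq1$. By asymptotic flatness, $U_1$ is relatively compact and $U_j$ is empty for large $j$. For $x\in U_j$ define
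$$t_j(x)=\sup\{t\leq t_*:B(x,t)\subset U_j\}.$$
We claim that, with $t=t_j(x)$:
\begin{enumerate}
\item[(a)] $7j\eta-7\eta\leq A(\cdot,t)\leq7j\eta+6\eta$ on $B(x,t)$;
\item[(b)] $\overline{U_{j+1}}\cap B(x,t)$ has $g_t$-content at most $\theta t^{\gamma/2}$;
\item[(c)] $t_{j+1}(x)\leq C\theta t$ if $x\in U_{j+1}$;
\item[(d)] $t/8\leq t_j\leq4t$ on $\frac12B(x,t)$.
\end{enumerate}
We argue by induction. For $j=0$, (a) and (d) are trivial. For $j\geq1$, (c) for the previous generation shows that $t<t_*$. Thus $B(x,t)$ lies in $U_j$, but its closure does not. This gives (d), and with \eqref{equ:osc} it gives the upper bound in (a). By \eqref{equ:thin}, some point of $B(x,t)$ has $\int_0^t|\Ric|<\eta$, and the lower bound follows. Statement (b) follows from (a) and \eqref{equ:thin}. Finally, if $s=t_{j+1}(x)$, then $s\leq t$ and the set in (b) contains a $g_t$-ball of radius $\sqrt t\,(s/t)^{0.505}$. This proves (c).

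We construct compactly supported diffeomorphisms $\Psi_j$ such that the metrics $h_j=\Psi_j^*g_{t_*}$ satisfy
\begin{equation}\label{equ:induction}
|[h_j]_{g_t}|(x)\leq C_1\eta,\qquad\sqrt t\,|\nabla[h_j]_{g_t}|(x)\leq\Lambda\eta\qquad(x\in U_j,\ t=t_j(x)).
\end{equation}
Here norms and derivatives refer to $g_t$, with $t$ held fixed. We start with $\Psi_0=\operatorname{id}$.

{\it The correction.} Suppose $\Psi_j$ is given. By (d), there is a Whitney cover of $U_j$ by balls $B_i=\Lambda^{-1}B(x_i,s_i)$, where $s_i=t_j(x_i)$, such that the balls $4B_i$ have overlap at most $C$. Let $\phi_i$ be a subordinate partition of unity with the usual scale-invariant derivative bounds.

Consider one of the finitely many $B_i$ that meet $\overline{U_{j+1}}$. Rescale $g_{s_i}$ and use its normal coordinates to identify $B_i$ with the unit ball. Let $P_i$ be the Euclidean traceless part of $-\frac12\phi_i[h_j]_{g_{s_i}}$. By (d), \eqref{equ:small}, \eqref{equ:change} and \eqref{equ:induction}, we have $\|P_i\|_{C^1}\leq CC_1\eta$. By (b), the set $E_i=\overline{U_{j+1}}\cap\overline{4B_i}$ has content at most $C\theta\Lambda^\gamma$. For small $\theta$ we can therefore apply Lemma \ref{lemm:strain}, with $\tau=1/C_1$, to $E_i$ and a multiple of $P_i$. We obtain a field $v_i$ supported in $3B_i$ with $|Sv_i-P_i|\leq C\eta$ on $E_i$. Put $v=\sum v_i$.

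Fix $x\in U_j$, rescale so that $t_j(x)=1$, and use normal coordinates for $g_1$ at $x$. By \eqref{equ:small}, the metrics at times comparable to $1$ are $C\eta$-close to the Euclidean metric in $C^3$ on the unit ball. There is $C_2\geq1$, depending only on $C_1$, such that
\begin{equation}\label{equ:v1}
|v|+|Dv|\leq C_2\eta\quad\text{at }x.
\end{equation}
Suppose also that $x\in U_{j+1}$, and let $s=t_{j+1}(x)$. By (a) for $j$ and $j+1$, the metrics at times in $[s,1]$ agree on $B(x,s)$ up to a factor $1+C\eta$. By (c), $\sqrt s$ is much smaller than $1/\Lambda$ when $\theta$ is small. So if $x\in3B_i$, then $x$ has distance at least $c\sqrt s$ from the complement of $E_i$. Summing the estimates of Lemma \ref{lemm:strain} and using \eqref{equ:change}, we find at $x$ that
\begin{equation}\label{equ:v2}
|D^2v|\leq C_2\eta/\sqrt s,\qquad|2Sv+[h_j]_{g_1}|\leq C\eta+O(\eta^2).
\end{equation}

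The auxiliary metric $\bar g=\sum\phi_ig_{s_i}$ on $U_j$, with the sum over all $i$, is $C(\Lambda)\eta$-close to the Euclidean metric in $C^3$ on $\frac14B(x,1)$. Define $\psi(y)=\exp_y^{\bar g}v(y)$ on $U_j$, and $\psi(y)=y$ elsewhere. At $x$, \eqref{equ:v1} gives
$$|\psi(x)-x|\leq2C_2\eta,\qquad D\psi=I+Dv+O(\eta^2),\qquad|D^2\psi|\leq2|D^2v|+O(\eta^2).$$
Thus $\psi$ is a local diffeomorphism of $N\cong\RR^3$ that is the identity outside a compact subset of $U_j$. It is therefore a diffeomorphism. Set $\Psi_{j+1}=\Psi_j\circ\psi$.

{\it The estimates.} The metric $h_{j+1}$ is conformal to $\psi^*(g_1+[h_j]_{g_1})$. Since $|D[h_j]_{g_1}|\leq C\Lambda\eta$ on $\frac12B(x,1)$, we have at $x$
\begin{equation}\label{equ:new}
[h_{j+1}]_{g_1}=[h_j]_{g_1}+2Sv+O(\eta^2).
\end{equation}
Let $x\in U_{j+1}$. At $x$ we have $|g_s-g_1|\leq C\eta$. Integrating $\nabla\Ric$ from $s$ to $1$ also gives $|\nabla^{g_1}g_s|\leq C\eta/\sqrt s$. By \eqref{equ:change}, \eqref{equ:v2} and \eqref{equ:new},
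$$|[h_{j+1}]_{g_s}|(x)\leq C\eta+O(\eta^2).$$
Differentiating $\psi^*(g_1+[h_j]_{g_1})$ and using (c), we similarly obtain
$$\sqrt s\,|\nabla[h_{j+1}]_{g_s}|(x)\leq C(C_2+\Lambda\sqrt\theta)\eta+O(\eta^2).$$
Choose $C_1$ larger than the constant in the first inequality, and then $\Lambda$ much larger than $C_2$. Finally choose $\theta$ and $\eta_0$ small. This gives \eqref{equ:induction} for $j+1$.

If instead $x\in U_j\setminus U_{j+1}$, then (a) gives $\int_0^{t_j(x)}|\Ric|(x,s)\,ds\leq14\eta$. By \eqref{equ:change}, \eqref{equ:v1} and \eqref{equ:new},
$$|[h_{j+1}]_{g_0}|(x)\leq C(C_1+C_2)\eta.$$
Later corrections are supported in $U_{j+1}$, so they do not change the metric at $x$. Every point lies in exactly one set $U_j\setminus U_{j+1}$. Hence $\Psi=\Psi_j$ has the required dilatation once $U_j$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\theta$ from Proposition \ref{prop:correct} and $L$ from Proposition \ref{prop:thin}. Choose $\delta_0$ so small that both propositions apply with $\eta=L\sqrt\delta$. Let $\Phi:(N,g_\infty)\to\RR^3$ be an isometry. Since $g_t\to g_\infty$ uniformly, for large $t_*$ the diffeomorphism $f=\Phi\circ\Psi:(N,g_0)\to\RR^3$ satisfies $H(f)\leq1+C\eta$.

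It remains to make $f$ smooth at the deleted point. Near infinity we have $f=\Phi$. In the asymptotic chart, the decay of the Christoffel symbols of $g_\infty$ gives $D^2\Phi=O(|x|^{-1-\alpha})$ for some $\alpha>0$. So $D\Phi$ tends to an orthogonal matrix $Q$, and $\Phi(x)=Qx+o(|x|)$. Interpolate between $\Phi$ and $Qx$ with a cutoff on a distant annulus $\{r<|x|<2r\}$. The result is a proper local diffeomorphism, hence a diffeomorphism, and its dilatation is still at most $1+C\eta$. After inversion in the source and target it is linear near the origin, so it extends to a diffeomorphism of $\Sp^3$. Since $g_0$ is conformal to $g$ and stereographic projection is conformal, this map has the required dilatation.
\end{proof}

We finish by showing that the rate is optimal.

\begin{prop}\label{prop:sharp}
There are smooth metrics $g^s$ on $\Sp^3$, defined for small $s>0$, such that $Y(g^s)\geq(1-Cs^2)Y_*$, while every $K$-quasiconformal homeomorphism $(\Sp^3,g^s)\to(\Sp^3,g_*)$ has $K\geq1+cs$.
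\end{prop}

\begin{proof}
Fix a nonzero smooth, traceless, symmetric, divergence-free matrix field $\sigma$ supported in the unit ball $B\subset\RR^3$. The linearized Cotton--York tensor of a generic perturbation supported in $B$ is an example. Let $g^s$ be the metric on $\RR^3\cup\{\infty\}$ that is conformal to $|dx|^2+s\sigma$ and has the round volume form.

The numerator of the Yamabe quotient of $g^s$ is a quadratic form $Q_s=Q_0+sQ'+O(s^2)$ on $W^{1,2}(\Sp^3)$. Each round metric is critical for total scalar curvature at fixed volume, so $Q'$ vanishes on the cone of minimizers for $s=0$. Let $\|u\|_{L^6}=1$ and $Q_s(u)\leq2Y_*$, so that $\|u\|_{W^{1,2}}\leq C$. If $d$ is the distance from $u$ to that cone, the Bianchi--Egnell inequality \cite{BE} states that $Q_0(u)\geq Y_*+cd^2$. Hence
$$Q_s(u)\geq Y_*+cd^2-Csd-Cs^2\geq Y_*-Cs^2.$$

Now let $f$ be $K$-quasiconformal for $g^s$. We may assume $K\leq1+s$, so that $f$ is $(1+Cs)$-quasiconformal for the round metric. By Reshetnyak's stability theorem \cite[Ch.~4]{Res}, after postcomposition with a M\"obius transformation we have $f(x)=x+v(x)$ on $B$, with $\int_B|Dv|^2\leq Cs^2$. Almost everywhere in $B$, the Euclidean strain of $Df^TDf$ equals both $s\sigma+O(K-1)$ and $2Sv+O(|Dv|^2)$. Since $\int\sigma:Sv=0$, integration against $\sigma$ gives $s\int|\sigma|^2\leq C(K-1)+Cs^2$, as required.
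\end{proof}

\end{document}
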